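\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{ques}[prop]{Question}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}

\begin{document}
\title[Eigenvalues of quadratic pencils]{Counting eigenvalues of quadratic pencils:\\ optimal damping and the\\ Helffer--Robert--Wang conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a bounded domain of dimension $d\ge2$ the decay rate of the damped wave equation is bounded independently of the damping. In dimension one Castro and Cox showed that it is not. The result follows from a lower bound of Weyl order on the number of eigenvalues, uniform in the damping. The same method gives the exact order of growth of the eigenvalues of $-\Delta+(P(x)-\lambda)^2$, and so proves the conjecture of Helffer, Robert and Wang in every dimension.
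\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\RR^d$ be a nonempty bounded open set and let $0\le a\in L^\infty(\Omega)$. Solutions of the damped wave equation
\[
\partial_t^2u+2a(x)\partial_tu-\Delta u=0,\qquad u|_{\partial\Omega}=0,
\]
have nonincreasing energy $\mathcal E(t)=\int_\Omega|\nabla u|^2+|\partial_tu|^2$. The \emph{decay rate} $\omega(a)$ is the supremum of all $\omega$ such that, for some $C$, every finite energy solution satisfies $\mathcal E(t)\le Ce^{-2\omega t}\mathcal E(0)$ for $t\geq 0$.

The optimal damping problem asks how large $\omega(a)$ can be. Let $E_1$ be the first Dirichlet eigenvalue of $\Omega$. The best constant damping is $a=\sqrt{E_1}$, with rate $\sqrt{E_1}$; larger constants overdamp the first mode. On an interval, Freitas \cite{Fr} found variable dampings that do better. Castro and Cox \cite{CC} then proved that $\sup_a\omega(a)=\infty$ on an interval, by approximating the singular damping $1/x$. As far as we know, it has remained open whether this can happen in higher dimensions. We show that it cannot.

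\begin{thm}\label{t:main}
Let $d\ge2$. For every nonempty bounded open set $\Omega\subset\RR^d$,
\[
\sup_{0\le a\in L^\infty(\Omega)}\omega(a)<\infty .
\]
If $\Omega$ is convex, this supremum lies between $\sqrt{E_1}$ and $C_d\sqrt{E_1}$, where $C_d$ depends only on $d$.
\end{thm}

We deduce this from a counting result. Call $\lambda\in\CC$ an eigenvalue if
\[
T(\lambda)=-\Delta+2\lambda a+\lambda^2:H^1_0(\Omega)\to H^{-1}(\Omega)
\]
is not invertible. Let $N_a(r)$ be the number of eigenvalues with $|\lambda|\le r$, counted with multiplicity. The domain enters only through the relative volume of its boundary layers,
\[
\beta_\Omega(\rho)=|\Omega|^{-1}\,\big|\{x\in\Omega:\dist(x,\partial\Omega)\le\rho\}\big| ,
\]
which tends to $0$ as $\rho\to0$.

\begin{thm}\label{t:count}
For each $d\ge2$ there is $c>0$ with the following property. If $\Omega\subset\RR^d$ is a nonempty bounded open set and $r>0$ satisfies $\beta_\Omega(1/(cr))\le c$, then
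\[
N_a(r)\ge c\,|\Omega|\,r^d\qquad\text{for every }0\le a\in L^\infty(\Omega).
\]
\end{thm}

The method also applies to the pencil
\[
L(\lambda)=-\Delta+(P(x)-\lambda)^2\quad\text{on }L^2(\RR^d).
\]
Here $P$ is a positive elliptic polynomial of degree $m\ge2$: it is real, and its top homogeneous part satisfies $P_m(x)>0$ for $x\ne0$. When $P$ is homogeneous, a nonzero solution of $L(\lambda)u=0$ shows that $\Delta_x+(P(x)\partial_y-\partial_t)^2$ is not analytic hypoelliptic; see \cite{PR,Ch,CHL}. Helffer, Robert and Wang \cite{HRW} proved that such eigenvalues $\lambda$ exist when $d$ is even and conjectured that they exist in every dimension; see also \cite{AR}. Let $N_P(r)$ count the eigenvalues with $|\lambda|\le r$, with multiplicity.

\begin{thm}\label{t:hrw}
Let $d\ge1$ and let $P$ be a positive elliptic polynomial of degree $m\ge2$. There is $C>0$ such that for all large $r$,
\[
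C^{-1}r^{d(m+1)/m}\le N_P(r)\le C\,r^{d(m+1)/m}.
\]
In particular $L(\lambda)$ has infinitely many eigenvalues.
\end{thm}

\subsection{Previous works and the method of the proof}
The decay rate was identified spectrally by Cox and Zuazua \cite{CZ} on an interval. For smooth data in any dimension, Lebeau \cite{Le} expressed it through the eigenvalues and the averages of $a$ along rays. Ray averages cannot give Theorem~\ref{t:main}, since every ray reaches the boundary, where $a$ may be very large. For a fixed damping the eigenvalues obey a Weyl law (Markus--Matsaev \cite{MM}, Sj\"ostrand \cite{Sj00}), but the range in which it holds depends on $a$. Planar examples are studied in \cite{AL}, and singular dampings on an interval in \cite{FHS}.

Eigenvalues of $L(\lambda)$ were found for $d=1$ by Pham The Lai and Robert \cite{PR} and by Christ \cite{Ch}. Chanillo, Helffer and Laptev \cite{CHL} treated $d=2,3$ under conditions on the degree. The proof in \cite{HRW} uses the leading coefficient of a semiclassical trace expansion, which vanishes when $d$ is odd. Aboud and Robert \cite{AR} computed further coefficients and obtained partial results in odd dimensions. These are the best earlier results known to us.

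Our argument resembles the scheme by which Jin and Tao \cite{JT}, building on Jin and Zworski \cite{JZ}, count Pollicott--Ruelle resonances, and for damped waves we use their device of a finite rank absorbing term. An absorbing term makes the operator invertible and produces a determinant whose logarithm is at most a phase space volume. That upper bound controls the remainder in a \emph{local} trace formula. A term of known sign, which the remainder cannot account for, then forces a lower bound. We use the trace formula in the following integrated form, which is classical function theory. Throughout,
\[
\DD=\{z\in\CC:|z|<2\},\qquad b(z,\zeta)=\frac{2(z-\zeta)}{4-\bar\zeta z}.
\]

\begin{prop}\label{p:local}
Let $z_0\in\DD$ and $C_0,V>0$. Let $F$ be holomorphic on $\DD$, with finitely many zeros $z_1,\dots,z_n$, and suppose that
\begin{equation}\label{e:apriori}
\log|F|\le C_0V\ \text{ on }\DD,\qquad \log|F(z_0)|\ge-C_0V .
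\end{equation}
Then
\begin{equation}\label{e:local}
\log|F(z)|=\sum_{j=1}^n\log|b(z,z_j)|+V\,v(z)
\end{equation}
with $v$ harmonic on $\DD$. On each compact subset of $\DD$ we have $|v|\le C$, and $F$ has at most $CV$ zeros there. The constant $C$ depends only on $C_0$, $z_0$ and the subset.
\end{prop}

In \cite{JT} the term of known sign comes from a closed orbit. Here it comes from the behaviour of the phase space density at $z=0$. For $L(\lambda)$ we evaluate \eqref{e:local} on the real axis, which runs through the region occupied by the eigenvalues but on which the operator is positive. The limit is not smooth at $0$. Sj\"ostrand \cite{Sj97} obtained resonances from singularities of phase space volumes in a similar way.

For Theorem~\ref{t:count} there is no bound on $a$, and two more steps are needed. First, we show that if there are few real eigenvalues, then the damping is negligible outside a subspace of small dimension. Second, this gives only a one-sided estimate for the determinant in the left half-plane, and we contradict it with Hopf's lemma. The idea of playing a one-sided determinant bound against the absence of zeros is borrowed from McKenzie's work \cite{McK} on non-backtracking matrices.

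\subsection{Organization of the paper}
Section~\ref{s:prelim} collects facts on determinants and heat traces and proves Proposition~\ref{p:local}. Sections~\ref{s:upper} and~\ref{s:lower} prove the two bounds of Theorem~\ref{t:hrw}. Section~\ref{s:damped}, which is independent of them, proves Theorems~\ref{t:count} and~\ref{t:main}. Section~\ref{s:further} discusses singular dampings and the one-dimensional case.

\section{Setup and preliminaries}\label{s:prelim}

\subsection{Multiplicities and determinants}
Let $A(z)$ be a holomorphic family of Fredholm operators of index zero on a connected open set, invertible at some point. The points where $A(z)$ is not invertible are isolated. Each has a finite multiplicity in the sense of Gohberg and Sigal, and this is at least $\dim\ker A(z)$. Multiplicities do not change when $A$ is multiplied by invertible holomorphic families. If $A-I$ is holomorphic in the trace class, they are the orders of the zeros of $\det A$. See \cite[Appendix C]{DZ}.

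This applies to $T(\lambda)$, a compact perturbation of the isomorphism $T(0)$. It also applies to $L(\lambda)=L(0)-2\lambda P+\lambda^2$ on the domain of the self-adjoint operator $L(0)$. Indeed, $L(0)$ is positive with compact resolvent, and $P$ is bounded on its form domain, hence relatively compact.

We write $\|\cdot\|_p$ for Schatten norms. For $R$ of trace class,
\begin{equation}\label{e:det}
\log|\det(I+R)|\le\|R\|_1,\qquad
-\log|\det(I+R)|\le\|(I+R)^{-1}\|\,\|R\|_1,
\end{equation}
the second when $I+R$ is invertible.

\subsection{Heat traces}
The next two lemmas are standard. We include the proofs because we need their uniformity.

\begin{lem}\label{l:heat}
Let $U_h\ge0$ be continuous on $\RR^d$, with $U_h(y)\ge c|y|^{2m}-C$ and $U_h\to U_0$ locally uniformly as $h\to0$. Put $\theta_h(t)=h^d\tr e^{-t(-h^2\Delta+U_h)}$. Then for $t>0$,
\[
\theta_h(t)\le C'\,t^{-d/2}\big(1+t^{-d/(2m)}\big),\qquad
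\lim_{h\to0}\theta_h(t)=(4\pi t)^{-d/2}\int e^{-tU_0(y)}\,dy,
\]
where $C'$ depends only on $c,C,d,m$.
\end{lem}

\begin{proof}
By the Feynman--Kac formula \cite{Si},
\[
\theta_h(t)=(4\pi t)^{-d/2}\int\mathbb E\exp\Big(-\int_0^tU_h(y+h\gamma_s)\,ds\Big)\,dy,
\]
where $\gamma$ is a Brownian bridge from $0$ to $0$ whose law does not depend on $h$. Jensen's inequality in $s$ gives $\theta_h(t)\le(4\pi t)^{-d/2}\int e^{-tU_h}$. This implies the stated bound and, by dominated convergence, the upper half of the limit. Fatou's lemma gives the lower half.
\end{proof}

Let $H$ be the Dirichlet Laplacian $-\Delta$ on $\Omega$, with eigenvalues $E_j$ and orthonormal eigenfunctions $e_j$. Put $c_d=(2\pi)^{-d}|\mathbb S^{d-1}|$.

\begin{lem}\label{l:weyl}
{\rm(a)} For $K>0$ and $x\in\Omega$ we have $\sum_{E_j\le K^2}|e_j(x)|^2\le CK^d$, with $C=C(d)$.

{\rm(b)} Along any sequence of domains for which $\beta_\Omega(\rho)\to0$ for every fixed $\rho$,
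\[
\frac1{|\Omega|}\sum_jf\big(\sqrt{E_j}\big)\longrightarrow c_d\int_0^\infty f(y)\,y^{d-1}\,dy
\]
for every bounded, compactly supported, piecewise continuous $f$ on $[0,\infty)$.
\end{lem}

\begin{proof}
The Dirichlet heat kernel satisfies $p^\Omega_t(x,x)\le(4\pi t)^{-d/2}$. Taking $t=K^{-2}$ gives (a). If $\dist(x,\partial\Omega)>\rho$, then $p_t^\Omega(x,x)\ge p_t^{B(0,\rho)}(0,0)$, and the right side tends to $(4\pi t)^{-d/2}$ as $\rho\to\infty$. Hence
\[
|\Omega|^{-1}\sum_je^{-tE_j}\to(4\pi t)^{-d/2}=c_d\int_0^\infty e^{-ty^2}y^{d-1}\,dy
\]
for each $t>0$. The continuity theorem for Laplace transforms gives (b).
\end{proof}

\subsection{Proof of the local trace formula}
\begin{proof}[Proof of Proposition~\ref{p:local}]
Put $\tilde F=F/\prod_jb(\cdot,z_j)$. It has no zeros, so $v=V^{-1}\log|\tilde F|$ is harmonic. Since $|b(z,\zeta)|\to1$ as $|z|\to2$, the maximum principle gives $v\le C_0$. Since $|b|\le1$,
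\begin{equation}\label{e:vlower}
v(z_0)\ge V^{-1}\log|F(z_0)|\ge-C_0 .
\end{equation}
Harnack's inequality for $C_0-v$ now bounds $v$ on compact sets. Finally, \eqref{e:local} at $z_0$ gives $\sum_j\log(1/|b(z_0,z_j)|)\le2C_0V$. Every term is nonnegative, and those with $z_j$ in a given compact set are bounded below by a positive constant.
\end{proof}

We shall use the formula through the following consequence.

\begin{lem}\label{l:few}
Let $F_k,V_k$ satisfy \eqref{e:apriori} with fixed $z_0$ and $C_0$, and suppose that $F_k$ has $o(V_k)$ zeros in $\DD$. Then, along a subsequence, $V_k^{-1}\log|F_k|$ converges to a harmonic function $v$ on $\DD$, both in $L^1_{\rm loc}(\DD)$ and in $L^1_{\rm loc}((-2,2))$. Moreover,
\[
v(z_0)\ge\liminf_k V_k^{-1}\log|F_k(z_0)|.
\]
\end{lem}

\begin{proof}
The harmonic functions in \eqref{e:local} converge locally uniformly along a subsequence. We have $|z-\zeta|/4\le|b(z,\zeta)|\le1$. So $\log|b(\cdot,\zeta)|$ is bounded in $L^1(\DD)$ and in $L^1((-2,2))$, uniformly in $\zeta\in\DD$. The sum in \eqref{e:local} is therefore $o(V_k)$ in both norms. The last claim follows from \eqref{e:vlower}.
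\end{proof}

\section{Upper bound on the number of eigenvalues}\label{s:upper}

This section and the next concern $L(\lambda)$. For $\tau\ge1$ put
\[
x=\tau^{1/m}y,\qquad\lambda=\tau z,\qquad h=\tau^{-(m+1)/m}.
\]
Then $\tau^{-2}L(\tau z)$ is unitarily equivalent to
\[
L_h(z)=-h^2\Delta+(P_\tau(y)-z)^2,\qquad P_\tau(y)=\tau^{-1}P(\tau^{1/m}y).
\]
We have $P_\tau\ge c|y|^m-C$ uniformly in $\tau$, and $P_\tau\to P_m$ locally uniformly. Thus Lemma~\ref{l:heat} applies to $U_h=(P_\tau-s)^2$, uniformly for $s\in[-2,2]$. Fix the integer $p=d+1$.

\subsection{Resolvent estimates}
\begin{lem}\label{l:res}
For $z\in\DD$ and $\sigma\ge5$ the operator $L_h(z)+\sigma$ is invertible, and
\[
\|(L_h(z)+\sigma)^{-1}\|\le2,\qquad\|(L_h(z)+\sigma)^{-1}\|_p^p\le Ch^{-d}.
\]
\end{lem}

\begin{proof}
Let $\Lambda=L_h(0)+1\ge1$. Since
\[
\Re(P_\tau-z)^2=(P_\tau-\Re z)^2-(\Im z)^2\ge\tfrac12P_\tau^2-4,
\]
we have $\Re(L_h(z)+\sigma)\ge\frac12\Lambda$ as forms. Hence $(L_h(z)+\sigma)^{-1}=\Lambda^{-1/2}Y\Lambda^{-1/2}$ with $\|Y\|\le2$. By H\"older's inequality it remains to bound
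\[
\tr\Lambda^{-p}=\frac1{\Gamma(p)}\int_0^\infty t^{p-1}e^{-t}\tr e^{-tL_h(0)}\,dt .
\]
This is $O(h^{-d})$ by Lemma~\ref{l:heat}, because $p>d/2+d/(2m)$.
\end{proof}

\subsection{The determinant}
The constant $5$ serves as the absorbing term. It is not of finite rank, so we take a $p$-th order difference to reach the trace class. Define the rational function
\[
f(E)=\prod_{j=0}^p(E+5j)^{(-1)^j\binom pj}.
\]
Frullani's integral gives
\begin{equation}\label{e:frullani}
\log f(E)=-\int_0^\infty(1-e^{-5t})^p\,e^{-tE}\,\frac{dt}t,\qquad E>0 .
\end{equation}
In particular $f(E)-1=O(E^{-p})$ at infinity.

It follows that $f-1$ is a linear combination of products of at least $p$ factors $(E+5j)^{-1}$ with $j\ge1$. To see this, write the denominator of $f$ as $\prod_{i\le M}(E+\sigma_i)$. The numerator of $f-1$ has degree at most $M-p$. Expand it in the basis $\prod_{i\le l}(E+\sigma_i)$, $0\le l\le M-p$.

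By Lemma~\ref{l:res} and H\"older's inequality, $f(L_h(z))-I$ is holomorphic on $\DD$ with values in the trace class, and its trace norm is $O(h^{-d})$. So
\begin{equation}\label{e:Fh}
F_h(z)=\det f(L_h(z))\qquad\text{satisfies}\qquad\log|F_h|\le Ch^{-d}\ \text{ on }\DD .
\end{equation}
The function $f(E)(E+5)/E$ tends to $1$ at infinity, and its zeros and poles lie among the points $-5j$, $j\ge1$. Hence $f(L_h(z))$ equals $L_h(z)(L_h(z)+5)^{-1}$ times an invertible holomorphic family. The zeros of $F_h$ are therefore the numbers $\lambda/\tau\in\DD$ with $\lambda$ an eigenvalue of $L$, with the same multiplicities.

\subsection{Proof of the upper bound}
For real $s\in(-2,2)$ the operator $L_h(s)$ is self-adjoint and positive. Summing \eqref{e:frullani} over its eigenvalues gives
\begin{equation}\label{e:real}
h^d\log F_h(s)=-\int_0^\infty(1-e^{-5t})^p\,h^d\tr e^{-tL_h(s)}\,\frac{dt}t .
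\end{equation}
By Lemma~\ref{l:heat} the integrand is dominated by a fixed integrable function, so \eqref{e:real} is bounded uniformly in $h$ and $s$. Together with \eqref{e:Fh}, this verifies \eqref{e:apriori} with $z_0=0$ and $V=h^{-d}$. Proposition~\ref{p:local} gives
\[
N_P(\tau)\le Ch^{-d}=C\tau^{d(m+1)/m}.
\]

\section{Lower bound on the number of eigenvalues}\label{s:lower}

\subsection{The trace on the real axis}
Let $\alpha=d/m$. The image of Lebesgue measure under $P_m$ is $\kappa\,s_+^{\alpha-1}ds$ for some $\kappa>0$. By \eqref{e:real}, Lemma~\ref{l:heat} and dominated convergence, for every $s\in(-2,2)$,
\begin{equation}\label{e:limit}
h^d\log F_h(s)\longrightarrow-\kappa\,(g*\nu)(s),
\end{equation}
where $\nu(s)=s_+^{\alpha-1}$ and
\[
g(s)=\int_0^\infty(1-e^{-5t})^p\,(4\pi t)^{-d/2}\,e^{-ts^2}\,\frac{dt}t .
\]
The function $g$ is bounded and continuous. It is smooth away from $0$, with
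\begin{equation}\label{e:gdecay}
|g^{(k)}(s)|\le C_k|s|^{d-2p-k}=C_k|s|^{-d-2-k}.
\end{equation}
In particular $g*\nu$ is well defined and continuous.

\begin{lem}\label{l:sing}
The function $g*\nu$ is not $C^\infty$ in any neighbourhood of $0$.
\end{lem}

\begin{proof}
Let $\chi\in C_c^\infty(\RR)$ equal $1$ near $0$. The function $(1-\chi)\nu$ is smooth, and all its derivatives are $O((1+|s|)^{\alpha-1})$. By \eqref{e:gdecay}, its convolution with $g$ is smooth.

The function $g*(\chi\nu)$ is smooth away from $0$, and all its derivatives are integrable at infinity. If it were smooth near $0$, its Fourier transform would decay faster than every power. However, $|\widehat{\chi\nu}(\xi)|\sim\Gamma(\alpha)|\xi|^{-\alpha}$ as $|\xi|\to\infty$, and
\[
\hat g(\xi)=\int_0^\infty(1-e^{-5t})^p\,(4\pi t)^{-d/2}\sqrt{\pi/t}\;e^{-\xi^2/(4t)}\,\frac{dt}t\ \ge\ c\,|\xi|^{-d-1}
\]
for $|\xi|\ge1$. The last inequality holds because the integrand is positive, so we may keep only $t\in[\xi^2,2\xi^2]$.
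\end{proof}

\subsection{Proof of the lower bound}
Suppose that $h^dN_P(2\tau)\to0$ along a sequence $\tau\to\infty$. Then $F_h$ has $o(h^{-d})$ zeros in $\DD$. By Lemma~\ref{l:few}, a subsequence of $h^d\log|F_h|$ converges in $L^1_{\rm loc}((-2,2))$ to the restriction of a harmonic function. By \eqref{e:limit} this restriction is $-\kappa\,g*\nu$, which contradicts Lemma~\ref{l:sing}. Hence $\liminf_{\tau\to\infty}h^dN_P(2\tau)>0$, and Theorem~\ref{t:hrw} is proved.

\section{Damped waves with arbitrary damping}\label{s:damped}

\subsection{Reduction to large domains}
Suppose that Theorem~\ref{t:count} fails in some dimension $d\ge2$. Then there are $\epsilon_k\to0$ and $\Omega_k,a_k,r_k$ with
\[
\beta_{\Omega_k}\big(1/(\epsilon_kr_k)\big)\le\epsilon_k,\qquad N_{a_k}(r_k)<\epsilon_k|\Omega_k|r_k^d .
\]
Put $M_k=\epsilon_k^{-1/(2d)}$ and $h_k=M_k/r_k$. Replace $\Omega_k$ by $\Omega_k/h_k$ and $a_k$ by $h_ka_k(h_k\,\cdot)$. This multiplies the eigenvalues by $h_k$. After the rescaling,
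\[
\beta_{\Omega_k}\big(1/(\epsilon_kM_k)\big)\le\epsilon_k,\qquad N_{a_k}(M_k)<\epsilon_k^{1/2}|\Omega_k| .
\]
Both $M_k$ and $1/(\epsilon_kM_k)$ tend to infinity.

From now on we drop the index $k$, write $V=|\Omega|$, and take all limits along this sequence. We have shown that
\begin{equation}\label{e:hyp}
\beta_\Omega(\rho)\to0\quad\text{and}\quad N_a(\rho)=o(V)\qquad\text{for every fixed }\rho>0 .
\end{equation}
We shall derive a contradiction from \eqref{e:hyp}.

\subsection{Overdamping}
For $\mu\ge0$ let
\[
q_\mu(u)=\|\nabla u\|^2+\mu^2\|u\|^2-2\mu\int a|u|^2,\qquad u\in H_0^1(\Omega),
\]
be the quadratic form of $T(-\mu)$. The following eigencurve argument is standard.

\begin{lem}\label{l:index}
The negative index of $q_\mu$ is at most $N_a(\mu)$. In particular $q_\mu\ge0$ on a subspace $\mathcal F_\mu\subset H_0^1(\Omega)$ of codimension at most $N_a(\mu)$.
\end{lem}

\begin{proof}
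The min-max values of $q_\mu$ are continuous in $\mu$ and positive at $\mu=0$. Each one that is negative at $\mu$ therefore vanishes at some $\mu'\in(0,\mu)$. If $l$ of them vanish at the same $\mu'$, then $\dim\ker T(-\mu')\ge l$.
\end{proof}

Put $\|u\|_{H^1}^2=\|\nabla u\|^2+\|u\|^2$ and
\[
X=(H+1)^{-1},\qquad B=X^{1/2}aX^{1/2}\ge0 .
\]
The operator $B$ is compact. Its eigenvalues are the min-max values of $\int a|u|^2/\|u\|_{H^1}^2$ on $H^1_0(\Omega)$.

\begin{prop}\label{p:small}
Under \eqref{e:hyp}, for every fixed $\eta\in(0,1)$ the operator $B$ has $o(V)$ eigenvalues larger than $6\eta$.
\end{prop}

\begin{proof}
Let $K=1/\eta$ and fix $\ell\ge1$. Constants $C$ in this proof depend only on $d$. Split $u\in H_0^1(\Omega)$ as $u=u_1+u_2$, where $u_1$ is the projection onto $\mathcal L=\operatorname{span}\{e_j:E_j\le K^2\}$. We impose linear conditions on $u$ under which $\int a|u|^2$ is small, and we count them.

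\emph{Step 1: high frequencies.} Require $u_2\in\mathcal F_K$. By \eqref{e:hyp} these are $o(V)$ conditions. Since $K\|u_2\|\le\|\nabla u_2\|$,
\begin{equation}\label{e:high}
\int a|u_2|^2\le\frac{\|\nabla u_2\|^2+K^2\|u_2\|^2}{2K}\le\eta\,\|u\|_{H^1}^2 .
\end{equation}

\emph{Step 2: the damping is small on most cubes.} Tile $\RR^d$ by closed cubes $Q$ of side $\ell$, and let $Q^*$ be the concentric open cube of side $3\ell$. Choose $\psi_Q\in C_c^\infty(Q^*;[0,1])$ equal to $1$ on $Q$, with $|\nabla\psi_Q|\le C/\ell$. A cube with $Q^*\subset\Omega$ is called \emph{good} if $q_{1/\ell}(\psi_Q)\ge0$, and \emph{bad} otherwise.

The cubes fall into $3^d$ classes, in each of which the $Q^*$ are disjoint. Within one class, the functions $\psi_Q$ of the bad cubes span a space on which $q_{1/\ell}$ is negative definite. By Lemma~\ref{l:index} there are at most $3^dN_a(1/\ell)=o(V)$ bad cubes.

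On a good cube, $\frac2\ell\int_Qa\le C\ell^{d-2}$. So the union $G$ of the good cubes satisfies
\begin{equation}\label{e:good}
\int_Ga\le CV/\ell .
\end{equation}
Let $\chi(x)=\max(0,1-\dist(x,\Omega\setminus G))$. Then $\chi=1$ on $\Omega\setminus G$ and $|\nabla\chi|\le1$. A point of $\Omega$ where $\chi>0$ lies either in $Q^*$ for a bad cube $Q$, or within distance $3\ell\sqrt d+1$ of $\partial\Omega$. By \eqref{e:hyp},
\begin{equation}\label{e:supp}
|\Omega\cap\{\chi>0\}|=o(V).
\end{equation}

\emph{Step 3: low frequencies.} Require $\chi u_1\in\mathcal F_1$, which is again $o(V)$ conditions. Then
\begin{equation}\label{e:low}
\int a|u_1|^2\le\int_Ga|u_1|^2+\int a|\chi u_1|^2\le\int_Ga|u_1|^2+\|\chi u_1\|_{H^1}^2 .
\end{equation}
View the two terms on the right as nonnegative forms on $\mathcal L$, with the $L^2$ norm. By Lemma~\ref{l:weyl}(a) and \eqref{e:good}, the first has trace at most $CK^dV/\ell$. For the second, testing the equation of $e_j$ against $\chi^2e_j$ gives
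\[
\|\nabla(\chi e_j)\|^2=E_j\|\chi e_j\|^2+\|e_j\nabla\chi\|^2 .
\]
Its trace is therefore at most $CK^{d+2}|\Omega\cap\{\chi>0\}|$, which is $o(V)$ by \eqref{e:supp}.

A nonnegative form of trace $\theta$ is bounded by $\eta\|\cdot\|^2$ on a subspace of codimension at most $\theta/\eta$. After $CK^dV/(\ell\eta)+o(V)$ more conditions, \eqref{e:low} thus gives $\int a|u_1|^2\le2\eta\|u\|_{H^1}^2$.

\emph{Conclusion.} Combining this with \eqref{e:high}, we get $\int a|u|^2\le6\eta\|u\|_{H^1}^2$ on a subspace of codimension at most $CK^dV/(\ell\eta)+o(V)$. By min-max, this also bounds the number of eigenvalues of $B$ above $6\eta$. Since $\ell$ is arbitrary, the proposition follows.
\end{proof}

By a diagonal argument we can choose $\eta=\eta_k\to0$ so that the spectral decomposition $B=B_0+B_1$, with $B_1=B\mathbf 1_{B>\eta}$, satisfies
\begin{equation}\label{e:split}
\|B_0\|\to0,\qquad\rank B_1=o(V).
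\end{equation}
There is no bound on $\|B_1\|$.

\subsection{The absorbing operator}
We remove the size of $B_1$ by conjugating with $S=(I+B_1)^{-1/2}$. Put
\[
A(z)=SX^{1/2}T(z)X^{1/2}S=S\big(I+(z^2-1)X+2zB\big)S .
\]
This family fails to be invertible exactly at the eigenvalues, with the same multiplicities. Since $S$ commutes with $B$,
\begin{equation}\label{e:anchor}
A(1)=(I+2B)(I+B_1)^{-1}\ge I .
\end{equation}
Let $\Pi=\mathbf 1_{H\le19}$. By Lemma~\ref{l:weyl}(a), $\rank\Pi\le CV$. Define
\[
\tilde A(z)=I+(z^2-1)X(I-\Pi)+2zB_0 .
\]
On $\DD$ we have $|z^2-1|\le5$, and $\|X(I-\Pi)\|\le1/20$. So $\|\tilde A(z)-I\|\le\frac12$ on $\DD$, for large $k$.

Next, $\|S\|\le1$, $\|SB_1S\|\le1$ and $\rank(S-I)=\rank B_1$. It follows that
\begin{equation}\label{e:diff}
A(z)-\tilde A(z)=(z^2-1)X\Pi+W(z),
\end{equation}
where $\|W(z)\|\le C$ on $\DD$ and $\rank W(z)\le3\rank B_1$. Thus $A$ becomes invertible on $\DD$ after a modification of rank $O(V)$. The function
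\[
F(z)=\det\big(\tilde A(z)^{-1}A(z)\big)
\]
is holomorphic on $\DD$, and its zeros are the eigenvalues in $\DD$, with multiplicity. We compare it with
\[
\varphi(z)=c_d\int_0^{\sqrt{19}}\log\Big|\frac{y^2+z^2}{y^2+1}\Big|\,y^{d-1}\,dy .
\]

\begin{prop}\label{p:det}
Under \eqref{e:hyp}:
\begin{enumerate}
\item[(a)] $\log|F|\le CV$ on $\DD$;
\item[(b)] $\log|F(1)|=o(V)$;
\item[(c)] $\limsup V^{-1}\log|F(z)|\le\varphi(z)$ for every $z\in\DD$ with $\Re z\ne0$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $\tilde AX\Pi=X\Pi+2zB_0X\Pi$, and hence $\tilde A^{-1}X\Pi=X\Pi-2z\tilde A^{-1}B_0X\Pi$. With \eqref{e:diff} this gives
\[
\tilde A(z)^{-1}A(z)=A^0(z)+R(z),\qquad A^0(z)=I+(z^2-1)X\Pi,
\]
where, uniformly on $\DD$,
\[
\|R(z)\|_1\le C\|B_0\|\rank\Pi+C\rank B_1=o(V)
\]
by \eqref{e:split}. Part (a) follows from \eqref{e:det}.

At $z=1$ we have $A^0=I$. By \eqref{e:anchor}, the inverse $(I+R(1))^{-1}=A(1)^{-1}\tilde A(1)$ has norm at most $3/2$. Both inequalities in \eqref{e:det} then give (b).

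If $\Re z\ne0$, then
\[
\|A^0(z)^{-1}\|\le\max\Big(1,\ \sup_{0\le E\le19}\Big|\frac{E+1}{E+z^2}\Big|\Big)<\infty ,
\]
and this bound does not depend on $k$. Applying \eqref{e:det} to $(A^0)^{-1}R$ gives
\[
\log|F(z)|\le\log|\det A^0(z)|+o(V)=\sum_{E_j\le19}\log\Big|\frac{E_j+z^2}{E_j+1}\Big|+o(V).
\]
Lemma~\ref{l:weyl}(b) now proves (c).
\end{proof}

\subsection{Proof of the main theorems}
\begin{proof}[Proof of Theorem~\ref{t:count}]
By Proposition~\ref{p:det}, the function $F$ satisfies \eqref{e:apriori} with $z_0=1$. By \eqref{e:hyp} it has $o(V)$ zeros in $\DD$. Lemma~\ref{l:few} and Proposition~\ref{p:det} therefore give a harmonic function $v$ on $\DD$ with
\[
v\le\varphi\ \text{ almost everywhere},\qquad v(1)\ge0=\varphi(1).
\]
Up to an additive constant, $\varphi$ is the logarithmic potential of the measure $c_d|y|^{d-1}dy$ on the segment $\{iy:|y|\le\sqrt{19}\}$. So $w=\varphi-v$ is continuous and nonnegative on $\DD$. Writing $z=x+iy$, it satisfies
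\begin{equation}\label{e:riesz}
\Delta w=2\pi c_d\,|y|^{d-1}\,\delta(x)\qquad\text{in }\DD .
\end{equation}

In the right half-disc $w$ is harmonic, nonnegative and zero at $1$. Hence it vanishes there, and by continuity it vanishes on the vertical diameter. By Schwarz reflection, the restriction of $w$ to the left half-disc extends to a harmonic function $\tilde w$ on $\DD$. Thus $w=\tilde w\,\mathbf 1_{x<0}$ and $\Delta w=-\partial_x\tilde w(0,y)\,\delta(x)$. Comparing with \eqref{e:riesz},
\begin{equation}\label{e:hopf}
-\partial_x\tilde w(0,y)=2\pi c_d\,|y|^{d-1},\qquad|y|<2 .
\end{equation}
In particular $\tilde w$ is not identically zero, so it is strictly positive in the left half-disc. Hopf's lemma at the origin gives $-\partial_x\tilde w(0,0)>0$. This contradicts \eqref{e:hopf}, because $d\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $c$ be as in Theorem~\ref{t:count}, and choose $r$ with $\beta_\Omega(1/(cr))\le c$. For every $a$ we have $N_a(r)>0$, so there is an eigenvalue $\lambda$ with $|\lambda|\le r$. If $T(\lambda)u_0=0$ with $u_0\ne0$, the solution $e^{\lambda t}u_0$ has energy $e^{2t\Re\lambda}\mathcal E(0)$. Hence $\omega(a)\le-\Re\lambda\le r$.

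Now let $\Omega$ be convex with inradius $\varrho$, and place the centre of an inscribed ball at the origin. For $0<t<1$ we have $(1-t)\Omega+B(0,t\varrho)\subset\Omega$. This gives $\beta_\Omega(\rho)\le d\rho/\varrho$, so we may take $r=d/(c^2\varrho)$. The inequality $E_1\ge\pi^2/(4\varrho^2)$ of Hersch and Protter \cite{Pr} yields $r\le C_d\sqrt{E_1}$. The lower bound is attained by the constant damping $a=\sqrt{E_1}$.
\end{proof}

\section{Further discussions}\label{s:further}

\subsection{Singular dampings}
The boundedness of $a$ was used only to know that $H_0^1(\Omega)\to L^2(a\,dx)$ is compact. Theorem~\ref{t:count} therefore holds, with the same constant and the same proof, for every measurable $a\ge0$ with this property. By Hardy's inequality this includes all positive multiples of $1/\dist(x,\partial\Omega)$ on a Lipschitz domain. On an interval, the damping $1/x$ extinguishes every solution in finite time \cite{CC,FHS}. In dimension $d\ge2$ no damping of this class can do so, since there is always an eigenvalue.

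\subsection{Dimension one}
The assumption $d\ge2$ entered only in the last line of the proof of Theorem~\ref{t:count}. For $d=1$, equation \eqref{e:hopf} has the solution $\tilde w=-2\pi c_1x$, which is positive in the left half-plane. This is what leaves room for the example of Castro and Cox. The distinction is that the density of states $c_d|y|^{d-1}$ vanishes at zero frequency exactly when $d\ge2$.

\subsection{The size of the optimal rate}
Our proof is by compactness and gives no numerical value for $C_d$. For a general domain, the bound it gives depends on the function $\beta_\Omega$, and we do not know whether this is necessary.

\begin{ques}
Let $d\ge2$. Does $\sup_a\omega(a)\le C_d\sqrt{E_1}$ hold for every bounded open set $\Omega\subset\RR^d$?
\end{ques}

\end{document}
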